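# THE FUNDAMENTAL LEMMA FOR KLOOSTERMAN INTEGRALS ON SPHERICAL VARIETIES

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We prove the fundamental lemma, for regular orbits and the full spherical Hecke algebra, for a general class of relative trace formulas that pair a spherical period with the Whittaker period. The orbital integrals depend only on the colors and spherical roots of the variety, and not on the ambient group. As applications we compare a Shalika period on $E_6$ with the Kuznetsov formula of $F_4$, a Shalika period on $Sp(6)$ with that of $G_2$, and linear periods on $GL(2n)$ with Bessel periods on $GSpin(2n+1)$. The results hold over local function fields and over $p$-adic fields of large residual characteristic. The proof combines Verdier duality with a mean square estimate.

## CONTENTS

I. Introduction and statement of results
II. Estimates over large residue fields
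III. Duality
IV. The comparison

# CHAPTER I. INTRODUCTION AND STATEMENT OF RESULTS

## 1. Introduction

**(1.1)** Let $\pi$ be a cuspidal automorphic representation of a split reductive group $G$. A nonzero period of $\pi$ over a spherical subgroup $H$ should force its parameter into a certain subgroup $\hat G'\subset\hat G$. The model case is the Shalika subgroup of $GL(2n)$, which detects symplectic parameters. Friedberg and Jacquet [FJ] proposed to study it through an identity of the form

$$\iint K_f(h^{-1},n)\,\psi(\eta(h)+\theta(n))\,dh\,dn=\iint K_{f'}(h'^{-1},n')\,\psi(\eta'(h')+\theta'(n'))\,dh'\,dn', \tag{1.1}$$

whose right side is the Kuznetsov formula of $G'$. Their aim was to find a generic member in each packet of $G'$. They proved the fundamental lemma for the unit elements of $GL(4)$ and $GSp(4)$ by computing both sides.

**(1.2)** Mao, Wan and Zhang [MWZ] conjecture that such identities are a general feature of the relative Langlands duality of [BZSV]: periods with the same dual data should have the same trace formula. They prove several cases in which $G'$ has rank one. Wan [W] reduces non-tempered spherical varieties to tempered ones. For classical groups, related identities come from the theta correspondence and from descent [MR1, MR2].

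The closest earlier result is due to Mao and Wan [MW]. They prove the fundamental lemma for the Shalika subgroup of $GL(2n)$, for regular orbits and all Hecke functions, over $p$-adic fields with $p$ odd. Their proof computes two families of Fourier transforms, supplied by the Godement–Jacquet and Langlands–Shahidi theories. They leave groups without such constructions to future work.

**(1.3)** We prove the fundamental lemma uniformly, for groups of any type and rank. Roughly, we allow the tempered homogeneous spherical varieties, possibly Whittaker-induced, whose spherical roots are simple roots or sums of two orthogonal simple roots. Section 2 gives the exact hypotheses. Periods related to central $L$-values are included. Among the applications, the comparison of $E_6$ with $F_4$ does not seem to be covered by any earlier method.

Over $\mathbb F_q((t))$ the argument has three steps.

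1. As $q\to\infty$, the mean square of an orbital integral is accounted for, up to $o(1/q)$, by orbits on which it is a rank one sum.
2. Products of orbital integrals along a moving divisor in the affine line are Verdier self-dual. A self-dual function of small mean square vanishes, so agreement in rank one implies agreement everywhere.
3. A Hecke operator is handled by letting it collide with a very dominant one.

Perverse sheaves were first used to compare Kloosterman integrals by Ngô [N]. Our spaces are variants of the Zastava spaces of [SW], and the cleanness argument is modeled on [FGV]. The vanishing criterion rests on Katz's orthogonality relations [K]. The idea that duality and a size bound determine local factors appears, for multiple Dirichlet series, in [DP].

**(1.4)** We do not treat singular orbits, smooth transfer, or small residual characteristic in characteristic zero. What we prove gives (1.1) for test functions that are supported in the open cell at the finitely many remaining places, where transfer is immediate. We draw no spectral consequences here.

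**(1.5)** Throughout, $F$ is a nonarchimedean local field with integers $\mathcal O$ and $q$ residue classes, and $\psi$ is an additive character of conductor $\mathcal O$. Haar measures give volume one to integral points. We write $K=G(\mathcal O)$, and $\Xi$ for its characteristic function.

## 2. Spherical Subgroups: Regular Double Cosets and Kloosterman Integrals

**(2.1)** Let $G$ be a split connected reductive group with smooth center over a field $k$. Fix a Borel subgroup $B=TN$, with simple roots $\Pi$ and pinning $u_{\pm\alpha}$. Let $\theta_\alpha:N\to\mathbb G_a$ be the simple root coordinates, and put $\theta=\sum\theta_\alpha$. A *datum* $(G,H,\eta)$ is defined by conditions (a)–(d) below.

**(a)** $H=H_0U^-$, where $LU$ is a standard parabolic subgroup, $LU^-$ is its opposite, and $H_0\subset L$ is connected reductive. The homomorphism $\eta:H\to\mathbb G_a$ comes from an $H_0$-invariant linear form on $\mathfrak u_1$, the quotient of $U^-$ by the root groups of level at least two. It is nondegenerate in the following sense. There is a polynomial $J$ on $\mathfrak u_1^*$ with $J(\eta)\ne0$ and $J(\,\cdot\circ\operatorname{Ad}l)=\chi(l)^{-1}J$ for $l\in L$, where $\chi$ is a positive multiple of the sum of the roots in $U$. The case $L=G$, $\eta=0$ is allowed.

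**(b)** $T=T_0\times A$ with $T_0\subset H_0$, and $H\times A\times N\to G$ is an open immersion.

Call the image $G^\circ$. Writing $g=han$, we regard $\eta$, the $\theta_\alpha$ and the characters of $A$ as functions on $G^\circ$. Put $w=\eta+\theta$.

**(c)** The character group of $A=T/T_0$ has a basis $(\Delta_i)$ of functions regular on $G$. For $i>r$ they have no zeros. For $i\le r$ they cut out distinct, reduced, geometrically irreducible divisors, the *colors*, whose union is $G-G^\circ$.

Let $X=H\backslash G$, with base point $x_0$ and open part $X^\circ=H\backslash G^\circ$. By (a), $\chi$ is trivial on $H_0$. The function $\Delta_\chi(u^-lu)=\chi(l)$ is regular on $X$, and its nonvanishing locus is the affine variety $H_0\backslash L\times U$. So $X$ is open in $\bar X=\operatorname{Spec}k[X]$.

Also $X$ has an invariant volume form. Evaluating it on the vector fields of $AN$ gives a regular function $\delta$, of weight $2\rho$, which vanishes on every color. Thus $\delta$ is a unit times $\prod_{i\le r}\Delta_i^{m_i}$ with $m_i\ge1$. The invariant measure on $X(F)$ is $|\delta(a)|\,da\,dn$.

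**(2.2)** Say that $\alpha\in\Pi$ *moves* the color $i$ if $\langle\Delta_i,\alpha^\vee\rangle\neq0$. We require that this pairing is then $1$. A computation in $SL(2)$ gives a function $\theta_{\alpha,i}$ with

$$\Delta_i(gu_{-\alpha}(s))=\Delta_i(g)(1+s\theta_{\alpha,i}(g)),\qquad \theta_{\alpha,i}(gu_{-\alpha}(s))=\frac{\theta_{\alpha,i}(g)}{1+s\theta_{\alpha,i}(g)}. \tag{2.1}$$

Here $\Delta_i\theta_{\alpha,i}$ is regular, and $\theta_{\alpha,i}-\theta_\alpha$ is a constant times $\alpha(a)^{-1}$. The function $\theta_{\alpha,i}$ does have a pole along the color $i$. Otherwise the second expression in (2.1) would be regular for $s=1$, although $\theta_{\alpha,i}$ takes the value $-1$.

**(d)** Each $\alpha$ moves a color $i(\alpha)$ with $\theta_{\alpha,i(\alpha)}=\theta_\alpha$. Each color $i$ is of one of three types, and carries a function $\gamma_i$ on $A$.

- *Type U.* One root $\alpha$ moves $i$, and it moves no other color. With $\gamma_i=\alpha(a)^{-1}$,
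$$\eta(gu_{-\alpha}(s))=\eta(g)+\frac{s\gamma_i}{1+s\theta_\alpha(g)}.$$
- *Type G.* Exactly two roots $\alpha\perp\beta$ move $i$, and they move no other color. The function $\eta$ is right $u_{-\alpha}$-invariant. With $\gamma_i=\alpha(a)^{-1}\beta(a)^{-1}$,
$$\theta_\beta(gu_{-\alpha}(s))=\theta_\beta(g)+\frac{s\gamma_i}{1+s\theta_\alpha(g)}.$$
- *Type T.* Each $\alpha$ moving $i$ moves exactly two colors $i(\alpha),i'(\alpha)$. The function $\eta$ is right $u_{-\alpha}$-invariant, and $\theta_\alpha-\theta_{\alpha,i'(\alpha)}=\alpha(a)^{-1}$. We put $\gamma_i=\sum_{i(\alpha)=i}\alpha(a)^{-1}$.

These are the formulas of the three basic rank one varieties: the Whittaker model of $SL(2)$, the group $SL(2)$, and the Hecke model. The characters $\alpha$ (types U, T) and $\alpha+\beta$ (type G) are trivial on $T_0$. We call them the *spherical roots*. If the formulas hold with nonzero constants in front of these characters, we rescale the pinning to make the constants $1$. Since $\langle2\rho,\alpha^\vee\rangle=2$, we have $m_i=2$ in types U and G, and $m_i=1$ in type T.

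**(2.3)** The regular double cosets are the $HaN$ with $a\in A(F)$. The normalized Kloosterman integral is

$$I(f,a)=|\delta(a)|^{1/2}\int_{H(F)}\int_{N(F)}f(han)\,\psi(\eta(h)+\theta(n))\,dn\,dh. \tag{2.2}$$

Two data *match* if their tori $A$ are identified so that the $\Delta_i$, the $\gamma_i$ and the sets of colors of type T correspond. A color of type G may thus correspond to one of type U.

## 3. Shalika, Linear and Bessel Subgroups

**(3.1)** In this section the characteristic is not $2$ or $3$, the derived groups are simply connected, and every character of $H$ extends to $G$. To check (c) it is then enough to find a basis of characters of $A$ given by units and by non-associated primes of the factorial ring $\bar k[G]$. Indeed $G-G^\circ$ is a divisor, because $G^\circ$ is affine. The equation of a component is an eigenfunction of $H\times B$, hence a monomial in the basis up to a unit.

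**(3.2)** Suppose that $\Pi=\Pi_+\sqcup\Pi_-\sqcup\Pi_0$ with $\Pi_+\perp\Pi_-$. Let $\alpha\mapsto\alpha^*$ be an isomorphism of diagrams $\Pi_+\to\Pi_-$ such that $\langle\beta,\alpha^\vee\rangle=\langle\beta,\alpha^{*\vee}\rangle$ for $\beta\in\Pi_0$. We consider the following cases, in Bourbaki's numbering.

| $G$ | $\alpha\mapsto\alpha^*$ | $H_0$ | $G'$ |
|---|---|---|---|
| $GL(2n)$ | $\alpha_j\mapsto\alpha_{2n-j}$, $j<n$ | $SL(n)$ | $GSpin(2n+1)$ |
| $Spin(2n+2)$ | $\alpha_n\mapsto\alpha_{n+1}$ | $SL(2)$ | $Sp(2n)$ |
| $Sp(6)$ | $\alpha_1\mapsto\alpha_3$ | $SL(2)$ | $G_2$ |
| $E_6$ | $\alpha_1\mapsto\alpha_6$, $\alpha_3\mapsto\alpha_5$ | $SL(3)$ | $F_4$ |

Let $L$ have simple roots $\Pi_+\cup\Pi_-$. Let $H_0$ be generated by the elements $u_{\pm\alpha}(s)u_{\mp\alpha^*}(-s)$ for $\alpha\in\Pi_+$. Then (b) holds, with $T_0$ generated by the cocharacters $\alpha^\vee-\alpha^{*\vee}$.

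The module $\mathfrak u_1$ has one summand for each $\beta\in\Pi_0$. As an $H_0$-module this summand is a matrix algebra, in which the root vector of $-\beta$ is an idempotent of rank one. Let $\eta$ be the sum of the traces. A product of powers of the determinants serves as $J$. We call $H$ the *Shalika subgroup*.

The weights $\omega_\beta$ ($\beta\in\Pi_0$) are those of principal minors. The weights $\omega_\alpha+\omega_{\alpha^*}$ are realized by the $H_0$-invariant pairing between the $U^-$-coinvariants of the two fundamental representations. These functions are prime, since their weights are indecomposable among the dominant weights trivial on $T_0$. This gives (c).

Finally, use

$$u_\alpha(v)u_{-\alpha}(s)=u_{-\alpha}\Big(\frac s{1+sv}\Big)\alpha^\vee(1+sv)\,u_\alpha\Big(\frac v{1+sv}\Big)$$

and, for $\alpha\in\Pi_+$, the relation $H_0au_{-\alpha}(s)=H_0au_{\alpha^*}(\alpha(a)^{-1}\alpha^*(a)^{-1}s)$. They show that the first colors have type U and the second have type G.

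The same construction with $\Pi_\pm$ empty gives the *Kuznetsov datum*, with $H=N^-$. The group $G'$ of the table has maximal torus $A$, simple roots $\beta$ and $\alpha+\alpha^*$, and simple coroots the images of those of $G$. Hence the Shalika datum of $G$ matches the Kuznetsov datum of $G'$.

**(3.3)** Let $n\geq 2$. The group $G=GL(2n)\times GL(1)$ acts on pairs $(p_1,p_2)$ of decomposable $n$-vectors with $p_1\wedge p_2\ne0$, the second factor scaling $p_1$ by its character $\epsilon$. Take the base point $p_1=\bigwedge_{j\le n}e_j$, $p_2=\bigwedge_{j\le n}(e_j+e_{2n+1-j})$. Its stabilizer $H\simeq GL(n)\times SL(n)$ defines the *linear datum*. Up to signs $H$ contains the group $H_0$ of the first row, and it meets $B$ in $T_0$.

The unit $p_1\wedge p_2$ has weight $\det+\epsilon$. The leading Plücker coordinates of $p_1$ and $p_2$ have weights $\omega_n+\epsilon$ and $\omega_n$, and are colors of type T. For the other colors, represent $(p_1,p_2)$ by the upper and lower halves of a square matrix. For $0<j<n$, take the determinant formed by its first $2n-j$ columns and the first $j$ columns of its upper half, padded with zeros. This has weight $\omega_j+\omega_{2n-j}+\epsilon$, and is a color of type G as in paragraph (3.2).

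The group $G'=GSpin(2n+1)\times GL(1)$ has the same torus $A$, with simple roots $\alpha'_j=\alpha_j+\alpha_{2n-j}$ for $j<n$ and $\beta=\alpha_n$. Let $L'$ have the single simple root $\beta$. Consider the torus of elements $(\operatorname{diag}(1,\dots,c,\dots,1),c^{-1})$, with $c$ in place $n$. It fixes the sum of the coordinates along $-\alpha'_1,\dots,-\alpha'_{n-2},-\alpha'_{n-1}-\beta$. This linear form is nondegenerate, since the quadratic invariant of the three-dimensional summand of $\mathfrak u_1^*$ does not vanish on it.

Conjugating the torus and the form by $u_{-\beta}(1)$ gives the *Bessel datum*. Its form is nonzero on every $u_{-\alpha'_j}$. The principal minors give colors of type U for $j<n$. The covectors of weights $\omega_n$ and $\omega_n-\beta$ in the spin representation give two colors of type T. After multiplying by the powers of $\epsilon$ that make these functions invariant, we get the weights listed above. So the linear and Bessel data match.

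## 4. The Main Theorem

**(4.1)** For matching data, the dual torus $\hat A$ embeds in both $\hat T$ and $\hat T'$.

**MAIN THEOREM.** *Let $(G,H,\eta)$ and $(G',H',\eta')$ be matching data over $k$. Let $f,f'$ be spherical Hecke functions whose Satake transforms agree on $\hat A$. Then*

$$I(f,a)=I'(f',a)\qquad\text{for all }a\in A(F)$$

*in each of the following cases.*

1. *$k$ is finite and $F=k((t))$.*
2. *$k=\mathbb Q$, and $F$ is $p$-adic with $p$ larger than a constant. The constant depends only on the data and on the highest weights occurring in $f,f'$.*

**COROLLARY 4.1.** *Consider a row of the table, or the pair of paragraph (3.3). Let $b$ be the homomorphism of Hecke algebras dual to $\hat G'\subset\hat G$. Then $I(f,a)=I'(b(f),a)$ for every spherical $f$ and every $a$. This holds over all local fields of characteristic greater than $3$, and over all $p$-adic fields with $p$ larger than a constant depending only on $G$.*

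Case 1 is proved in Sections 10 and 11, and the statements in characteristic zero in Section 12.

# CHAPTER II. ESTIMATES OVER LARGE RESIDUE FIELDS

## 5. The Orbital Integrals as Exponential Sums

**(5.1)** Until Section 12, $k$ is finite, $k'$ runs over its finite extensions, $q=|k'|$, and $F=k'((t))$. The symbols $O$ and $o$ refer to $q\to\infty$. Fix a nontrivial character $\psi_0$ of $k$. The characters of conductor $\mathcal O$ are

$$\psi_e(x)=\psi_0(\operatorname{tr}\operatorname{res}(ex\,dt)),\qquad e\in\mathcal O^\times,$$

and we regard (2.2) as a function of $(a,e)$.

Let $\Lambda=X_*(A)$, with basis $v_i$ dual to the $\Delta_i$. Put $\Lambda^+=\sum_{i\le r}\mathbb Z_{\ge0}v_i$ and $|\nu|=\sum_{i\le r}\nu_i$. Write $\nu'\le\nu$ if $\nu-\nu'\in\Lambda^+$. The *stratum* $\nu$ is $t^\nu A(\mathcal O)\times\mathcal O^\times$, and $\|\cdot\|_\nu$ is the $L^2$ norm for its probability measure. The image of $\lambda\in X_*(T)$ in $\Lambda$ is written $\bar\lambda$.

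An *Artin constant* is the trace of $\mathrm{Frob}_{k'}$ on a virtual representation of $\mathrm{Gal}(\bar k/k)$ with finite image, viewed as a function of $k'$. A *virtual representation* $V$ of $\hat G$ will mean a finite combination of irreducibles $V_\lambda$ with Artin constants as coefficients. Let $\check f_V$ have Satake transform $\operatorname{ch}V$, and put $f_V(g)=\check f_V(g^{-1})$. We write $I_V=I(f_V,\cdot)$, $I_\lambda=I_{V_\lambda}$, and $I=I_0$.

**(5.2)** Put $\Phi(g)=\int_H\Xi(hg)\psi(\eta(h))\,dh$. The Casselman–Shalika formula [CS, FGKV] says that $\int_N\check f_{V_\lambda}(n^{-1}t^\mu)\psi(\theta(n))\,dn$ equals $q^{-\langle\rho,\lambda\rangle}$ if $\mu=\lambda$, and zero otherwise. Therefore

$$I_\lambda(a)=|\delta(at^\lambda)|^{1/2}\int_N\Phi(at^\lambda n)\,\psi(\theta(t^\lambda nt^{-\lambda}))\,dn. \tag{5.1}$$

For $d\in\Lambda$ let

$$C_d=\{n\in N(F)/N(\mathcal O):x_0t^dn\in X(\mathcal O)\}.$$

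The coordinates of $n$ are regular functions on $X$ divided by powers of the $\Delta_i$. So $C_d$ is the set of $k'$-points of a $k$-variety in the affine Grassmannian, which we denote by the same letter. It is empty unless $d\in\Lambda^+$, and $C_0$ is a point.

By Lang's theorem $X(\mathcal O)=x_0K$. For $n\in C_d$, let $\eta(n)\in F/\mathcal O$ be the class of $\eta(h)$, where $ht^dn\in K$. For $z\in T(\mathcal O)$ and $d=\nu+\bar\lambda$, formula (5.1) becomes

$$I_\lambda(t^\nu z,e)=q^{-\langle\rho,d\rangle}\sum_{n\in C_d(k')}\psi_e\Big(\eta(n)+\sum_\alpha\alpha(z)^{-1}t^{\langle\alpha,\lambda\rangle}\theta_\alpha(n)\Big). \tag{5.2}$$

On the left, $z$ stands for its image in $A$. The sum depends only on $z,e$ modulo a power of $t$ independent of $k'$.

**LEMMA 5.1.** *Let $S^\mu=N(F)t^\mu K/K$. The set of $g\in\overline{S^\mu}$ with $x_0t^dg\in\bar X(\mathcal O)$ has dimension at most $\langle\rho,\mu+d\rangle$. In particular $\dim C_d\le\langle\rho,d\rangle$.*

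*Proof.* We follow [MV, SW]. Let $\Omega$ be an irreducible projective subvariety of this set. Decreasing $\mu$, we may assume that $\Omega$ meets $S^\mu$. Since $\delta$ is regular on $\bar X$, this forces $\langle2\rho,\mu+d\rangle\ge0$, which settles dimension zero.

The boundary of $S^\mu$ is a hyperplane section, equal to the union of the $\overline{S^{\mu-\alpha^\vee}}$ for $\alpha\in\Pi$ [MV, Proposition 3.1]. If $\dim\Omega>0$, then $\Omega$ meets it in codimension one, and induction applies. ∎

## 6. Rank One Sums and the Mean Square

**PROPOSITION 6.1.** *On the stratum $v_i$ we have, uniformly,*

$$I(a,e)=q^{-1/2}\big(\psi_e(\gamma_i(a))+o(1)\big)\quad\text{in type T},$$

$$I(a,e)=q^{-1}\sum_{y\in k'^\times}\psi_e\Big(\frac yt-\frac{t\gamma_i(a)}y\Big)+O(q^{-1})\quad\text{in types U and G}.$$

*In all cases $\|I\|_{v_i}^2=q^{-1}+o(q^{-1})$.*

*Proof.* The function $|\delta|^{1/2}I$ is the density of the push-forward to $A(F)$ of the measure $\psi_e(w)\,dx$ on $X(\mathcal O)$. Let $\alpha$ move $i$.

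In type T, a translation by $u_{-\alpha}(s)$ takes the generic point of the color into $G^\circ$. So $\eta$ has no pole along the color, and by (d) neither has $w-\gamma_i$. By the Lang–Weil estimate, the part of $X(\mathcal O)$ of valuation $v_i$ has volume $q^{-1}(1+o(1))$. It is stable under $A(\mathcal O)$, and the assertions follow.

In types U and G, first consider the points of valuation $v_i$ where $\theta_\alpha$ is integral. They reduce into a subvariety of codimension two and form an $A(\mathcal O)$-stable set. So they contribute $O(q^{-2})$ to the density.

At the other points $\theta_\alpha$ has a simple pole. By (2.1), the map $x\mapsto x'=xu_{-\alpha}(1)$ identifies these points with

$$\{x'\in X^\circ(\mathcal O):\operatorname{val}(1-\theta_\alpha(x'))=1\}.$$

Here $1-\theta_\alpha(x')=(1+\theta_\alpha(x))^{-1}$ and $a(x)=a(x')\,v_i(1-\theta_\alpha(x'))$. Hence each value $y\in k'^\times$ of the residue of $\theta_\alpha(x)$ has density $q^{-2}$.

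All coordinates of $x'$ are integral, and $\gamma_i(a)$ has a double pole. The $\theta_\beta$ for roots not moving $i$ are integral at $x$. Thus (d) gives

$$w(x)\equiv\theta_\alpha-\frac{\gamma_i}{1+\theta_\alpha}\equiv\frac yt-\frac{t\gamma_i}y\pmod{\mathcal O}.$$

This proves the second formula. Finally, for $c\ne0$ the equation $y-c/y=y'-c/y'$ has $2q+O(1)$ solutions. By orthogonality, the mean square over $e$ of the Kloosterman sum is $q+O(1)$. ∎

**PROPOSITION 6.2.** *If $\nu$ is none of $0,v_1,\dots,v_r$, then $\|I\|_\nu^2=o(q^{-1})$.*

*Proof.* Fix $e$ and a compact set $C\subset A(F)$. Let $N_0\subset N(F)$ be a large compact open subgroup, and let $\mathsf R$ denote right translation. The function $\int_{N_0}\psi(\theta(n))\mathsf R(n)\Phi\,dn$ has absolute value $|\delta(a)|^{-1/2}|I(a)|$ on $x_0aN_0$ for $a\in C$. Computing its norm on $X(F)$ gives

$$\int_C|I|^2\,da\le\int_{N_0}\langle\mathsf R(n)\Phi,\Phi\rangle\psi(\theta(n))\,dn=\operatorname{vol}X(\mathcal O)\cdot(\mathsf R(f^0)\Phi)(1), \tag{6.1}$$

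where $f^0=\Xi*(1_{N_0}\psi(\theta)\,dn)*\Xi$.

The Satake transform of $f^0$ is known (compare [LM]), and we recall the computation. For large $N_0$, the $N_0$-integral of the spherical vector of any unramified principal series is supported in $Bw_0N_0$ [CS, §2]. Its value at $w_0$ is the Jacquet integral $\prod_{\alpha>0}(1-q^{-1}e^{\alpha^\vee})$ [CS, Theorem 5.4]. The normalized pairing with the contragredient is the integral over $w_0N$ divided by $\sum_{x\in W}q^{-\ell(x)}$. So the transform is

$$\frac{\prod_{\alpha}(1-q^{-1}e^{\alpha^\vee})}{\sum_{x\in W}q^{-\ell(x)}}=1-q^{-1}\operatorname{ch}\hat{\mathfrak g}_{\rm der}+\sum_\lambda O(q^{-2})\operatorname{ch}V_\lambda.$$

The product is over all roots, and the last sum is over a fixed finite set.

Each $\check f_{V_\lambda}$ is a combination of the functions $q^{-\langle\rho,\mu\rangle}1_{Kt^\mu K}$. The coefficients are polynomials in $q^{-1}$ with nonnegative coefficients [L]. Since $Kt^\mu K/K\subset\overline{S^\mu}$, Lemma 5.1 shows that $\Phi$ is nonzero at $O(q^{\langle\rho,\mu\rangle})$ points of $Kt^\mu K/K$. At each such point its average over $e$ is at least $-1/(q-1)$.

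Hence the average of $(\mathsf R(\check f_{V_\lambda})\Phi)(1)$ is $O(1)$, and is bounded below by $-O(q^{-1})$. The average of $(\mathsf R(f^0)\Phi)(1)$ is therefore at most $1+O(q^{-2})$.

Now $\operatorname{vol}X(\mathcal O)=|X(k')|/|X^\circ(k')|=1+r/q+o(1/q)$. So (6.1) yields

$$\sum_\nu\|I\|_\nu^2\le1+r/q+o(1/q).$$

The stratum $0$ contributes $1$. By Proposition 6.1, the strata $v_i$ together contribute $r/q+o(1/q)$. ∎

For matching data the two propositions give

$$\|I-I'\|_\nu^2=o(q^{-1})\qquad\text{for every }\nu. \tag{6.2}$$

## 7. The Leading Term for a Hecke Function

**PROPOSITION 7.1.** *For each $V$ and $\nu$ there is an Artin constant $\tau$ with $\|I_V-\tau\|_\nu\to0$.*

*Proof.* Take $V=V_\lambda$ and use (5.2). Consider the morphism from $C_d$ to an affine space given by

$$\Theta=\big(\eta,(t^{\langle\alpha,\lambda\rangle}\theta_\alpha)_\alpha\big)\bmod\mathcal O.$$

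Since the center is smooth, the tuples $(e,(e\alpha(z)^{-1})_\alpha)$ form a subgroup of bounded index in $(\mathcal O^\times)^{1+|\Pi|}$. So the mean square of the sum over a component $\Omega$ is at most a constant times the number of pairs in $\Omega(k')^2$ with the same $\Theta$.

The normalized contribution of $\Omega$ thus tends to zero unless $\dim\Omega=\langle\rho,d\rangle$ and $\Theta$ is constant on $\Omega$. We show that $\Theta=0$ on such a component. The number of these components defined over $k'$ is then the required $\tau$.

Choose a central cocharacter of $L$ that pairs equally and positively with the simple roots outside $L$. It acts on $C_d$ by conjugation, preserves $\Omega$, and scales $\eta$ nontrivially. Hence $\eta=0$ on $\Omega$.

Fix $\alpha$, and let $x=x_0t^dn$ for a general $n\in\Omega(\bar k)$. Put $\vartheta=\theta_\alpha(x)$. In type T put $\vartheta'=\theta_{\alpha,i'(\alpha)}(x)$, and otherwise put $\vartheta'=\vartheta$. Let $j,j'\ge0$ be their pole orders.

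We claim that $j=j'$. This concerns only type T. Suppose that $j>j'$; the other case is symmetric. Take fields $k'$ over which $\Omega$ is defined. The points of $X(\mathcal O)$ with valuation $d$ and pole orders $j,j'$ have volume at least $(1+o(1))q^{-\langle\rho,d\rangle}$.

Translate this set by $u_{-\alpha}(s)$, with $s$ running over representatives of $(\mathcal O/t^j)^\times$. The translates are disjoint, because $1/\theta_\alpha\equiv s\bmod t^j$ on them. By (2.1), all but a proportion $O(1/q)$ of their points have valuation

$$d'=d-jv_{i(\alpha)}-j'v_{i'(\alpha)}.$$

So the points of valuation $d'$ have volume at least $(1+o(1))q^{j-\langle\rho,d\rangle}$. Lemma 5.1 bounds that volume by $O(q^{(j+j')/2-\langle\rho,d\rangle})$. This contradiction proves the claim.

If $j=0$ there is nothing more to prove. If $j>0$, we apply a geometric crystal operation in the sense of [BK]. Put $s=ct^j$, with $c$ in a Zariski neighborhood of $0$ in $\bar k$. Then $xu_{-\alpha}(s)=x_0t^dn_cz_c$, where $z_c\in T(\mathcal O)$ can be chosen with

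$$\alpha(z_c)=(1+s\vartheta)(1+s\vartheta').$$

In types U and G, take $z_c=\alpha^\vee(1+s\vartheta)$. In type T, the formula follows from (2.1) and $\vartheta-\vartheta'=\alpha(a)^{-1}$.

The curve $n_c$ passes through $n$, so it lies in $\Omega$. On it $\theta_\alpha(n_c)=\vartheta+ct^j\vartheta\vartheta'$. Since $\Theta$ is constant, $j\le\langle\alpha,\lambda\rangle$. Thus $t^{\langle\alpha,\lambda\rangle}\vartheta$ is integral. ∎

# CHAPTER III. DUALITY

## 8. Self-Dual Functions

**(8.1)** Identify $\bar{\mathbb Q}_\ell$ with $\mathbb C$. Let $\mathcal B$ be a $k$-variety. A family of functions $\phi$ on the sets $\mathcal B(k')$ is *self-dual* if it is the trace function of a virtual mixed complex whose Verdier dual has trace function $\bar\phi$.

Self-dual functions form a module over the Artin constants. If $\mathcal C\subset\mathcal B$ is smooth and closed of pure dimension $D$, then $q^{-D/2}1_{\mathcal C}$ is self-dual.

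**LEMMA 8.1.** *If $\phi$ is self-dual and $\sum_{b\in\mathcal B(k')}|\phi(b)|^2\to0$, then $\phi=0$.*

*Proof.* Write the class as $\sum n_j\mathcal K_j$, with distinct simple perverse sheaves and $n_j\ne0$. Each $\mathcal K_j$ is pure [BBD, 5.3.4]. Suppose that the sum is nonempty. Passing to the dual if necessary, we may assume that the largest weight $\omega$ is nonnegative.

On a stratum of dimension $d$, a perverse sheaf of weight $\omega'$ has stalks of weight at most $\omega'-d$. The square sum of its traces is therefore $O(q^{\omega'})$.

Choose a maximal support among the constituents of weight $\omega$. On a small smooth open subset of it, of dimension $D$, those constituents give a nonzero virtual lisse sheaf $\mathcal L$, pure of weight $\omega-D$. By the trace formula and Deligne's bounds [D], the square sum of the traces of $\mathcal L$ is $q^\omega(\mathsf T([k':k])+o(1))$. Here $\mathsf T$ is the trigonometric polynomial given by $H_c^{2D}(\mathcal L\otimes\mathcal L^\vee)$.

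By Schur's lemma, the mean value of $\mathsf T$ is the sum of the relevant $n_j^2$, which is positive. The lower weights contribute $o(q^{\omega/2})$ to the norm. So the square sum of $\phi$ does not tend to zero. ∎

## 9. Products of Kloosterman Integrals

**(9.1)** On the affine line we allow no marked point, one marked point $0$, or two marked points $0,y$ with $y$ variable. Accordingly put $P_0=1$, $t$, or $t(t-y)$. Attach a virtual representation to each marked point. Fix $\nu\in\Lambda$, with $\nu\in\Lambda^+$ if there is no marked point. Choose $\kappa$ large, and then $M$ large.

Let $\mathcal B$ classify:

- the point $y$, if present;
- monic polynomials $Q_i$ of degree $\nu_i+\kappa\deg P_0$, for $1\le i\le\dim A$;
- polynomials $z_i$ and $e$, prime to $P=P_0\prod Q_i$ and of degree less than $M\deg P$.

Define $a$ by $\Delta_i(a)=Q_iz_i/P_0^\kappa$. Let $D$ be the number of coordinates in $(y,z,e)$. For $b\in\mathcal B(k')$ put

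$$\mathcal I(b)=q^{-D/2}\prod_{\mathfrak p\mid P}I_{V(\mathfrak p)}(a,e). \tag{9.1}$$

The factor at $\mathfrak p$ is computed in the completion of $k'(t)$ at $\mathfrak p$. The representation $V(\mathfrak p)$ is the tensor product of those attached to marked points at $\mathfrak p$, and is trivial if there are none.

**PROPOSITION 9.1.** *The function $\mathcal I$ is self-dual.*

The proof occupies the rest of this section. By linearity we assume that the representations are irreducible.

**(9.2)** *A compactification.* For a ring $R$ and a monic $P\in R[t]$, put $R_P^+=\varprojlim R[t]/P^j$ and $R_P=R_P^+[1/P]$. Let $\operatorname{res}:R_P\to R$ be the total residue along $P$. The étale sheaf $G(R_P)/G(R_P^+)$ is the Beilinson–Drinfeld Grassmannian, which is ind-projective over $\mathcal B$.

Let $\mathcal S$ classify $y$ and a chain of modifications of the trivial bundle, one at each marked point. Each modification is bounded by the Schubert variety supporting the corresponding $f_V$. By [L], the weight zero intersection complex of that Schubert variety has trace function $\pm f_V$.

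Put $Y=N\backslash G$, with base point $y_0$, and $\bar Y=\operatorname{Spec}k[Y]$. The formula $\Delta_i(x,y_0g)=\Delta_i(xg^{-1})$ defines regular functions on $\bar X\times\bar Y$. The map

$$(a,g)\mapsto(x_0ag,y_0g) \tag{9.2}$$

identifies $A\times G$ with the locus where none of them vanishes. We choose $\kappa$ so that $P_0^\kappa\Delta_i(xm,\xi)$ is integral whenever $x,\xi$ are integral and $m$ represents the end of a chain in $\mathcal S$.

Let $\bar Z$ classify a point $b\in\mathcal B$, a point $g_1$ of the Grassmannian, and a chain of the above kind from $g_1$ to $g_2=g_1m$, subject to the closed conditions

$$x:=x_0ag_1\in\bar X(R_P^+),\qquad\xi:=y_0g_2\in\bar Y(R_P^+).$$

By (9.2), the matrix coefficients of $g_2^{\pm1}$ are regular functions of $(xm,\xi)$ divided by powers of the $\Delta_i$. So the poles of $g_2^{\pm1}$ and $g_1^{\pm1}$ are bounded by a power of $P$ independent of $M$. Thus $\bar Z\to\mathcal B$ is proper.

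Let $\jmath:Z\to\bar Z$ be the open set where $x$ lands in $X$ and $\xi$ lands in $Y$. Étale locally on $Z$ we can write $hag_1=k_1$ and $g_2=nk_2$, with $h\in H(R_P)$, $n\in N(R_P)$ and $k_1,k_2\in G(R_P^+)$. Then

$$W=\operatorname{res}\,e(\eta(h)+\theta(n))=\operatorname{res}\,e\,w(k_1mk_2^{-1}) \tag{9.3}$$

is a well defined regular function on $Z$.

**(9.3)** *Normalization.* Suppose we are given $y$, $e$, a chain with end $m$, and monic $Q_i$ of the prescribed degrees. Suppose also that we have $x\in\bar X(R_P^+)$ and $\xi\in\bar Y(R_P^+)$ with

$$P_0^\kappa\Delta_i(xm,\xi)=Q_i\tilde z_i,\qquad\tilde z_i\in(R_P^+)^\times.$$

By (9.2), $(xm,\xi)=(x_0\tilde ag,y_0g)$. Let $z_i$ be the remainder of $\tilde z_i$ modulo $P^M$. Then $\tilde a=a\tau$, with $\tau\in A(R_P^+)$ congruent to $1$ modulo $P^M$. Since $T$ acts on the left on $\bar Y$, the elements $g_2=\tau g$ and $g_1=g_2m^{-1}$ define a point of $\bar Z$. We call it the *normalization* of the given collection.

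It lies in $Z$ exactly when $x$ and $\xi$ land in $X$ and $Y$. At geometric points, the second formula in (9.3) remains valid with $x=x_0k_1$ and $\xi=y_0k_2$. Indeed, for large $M$, conjugation by $\tau$ does not change the polar parts of the $\theta_\alpha(n)$.

**(9.4)** *The trace function.* Let $\mathcal G$ be the group of $G$-valued jets modulo a high power $P_0^j$. Let $Z^\sharp\to Z$ be the $\mathcal G$-torsor of trivializations of $g_1$. We claim that $Z^\sharp\to\mathcal S$ is smooth, of relative dimension

$$j\deg P_0\dim G+(1+\dim A)M\deg P+\langle2\rho,\nu\rangle.$$

To lift a point along a surjection of Artin local rings, given a lift in $\mathcal S$, lift $m,e,k_1,k_2$. Weierstrass preparation supplies the $Q_i$, and normalization gives the required point. This proves smoothness.

The relative tangent space consists of the deformations of $e$ and the cokernel of the injective map

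$$(\mathfrak h\oplus\mathfrak n\oplus P^M\mathfrak a\oplus P_0^j\mathfrak g)\otimes\bar k_P^+\longrightarrow(\mathfrak g\oplus\mathfrak g)\otimes\bar k_P^+.$$

This map describes the changes of $(k_1,k_2)$ that preserve the normalized point. Without the factors $P^M$ and $P_0^j$, its determinant would be $\delta(a)$ up to a unit. The total order of $\delta(a)$ along $P$ is $\langle2\rho,\nu\rangle$, which proves the claim.

Let $\mathrm{IC}_Z$ be the weight zero intersection complex, and put $\mathcal K_\psi=\mathrm{IC}_Z\otimes\mathcal L_{\psi_0}(W)$. By the claim, $\mathrm{IC}_Z$ and $\mathrm{IC}_{\mathcal S}$ agree on $Z^\sharp$ up to the corresponding shift and twist. The rational points of a fiber of $\pi:Z\to\mathcal B$ form a product over the places dividing $P$. Comparing with (2.2), we find that $\pi_!\mathcal K_\psi$ has trace function $\pm\mathcal I$.

The dual of $\mathcal K_\psi$ is $\mathcal K_{\psi^{-1}}$, and $\bar Z$ is proper over $\mathcal B$. So Proposition 9.1 follows from the next lemma.

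**LEMMA 9.2.** $\jmath_!\mathcal K_\psi=R\jmath_*\mathcal K_\psi$.

*Proof.* Work over $\bar k$, and let $\zeta\in\bar Z-Z$. We construct a flow that fixes $\zeta$ and translates $W$. Suppose first that $x$ leaves $X$ at a zero $t_0$ of $P$.

*A stabilizer.* At $\zeta$, use the Iwasawa decomposition to write $ag_1=ulk_0$. Here $u\in U^-(\bar k(t))$, $l\in L(\bar k(t))$ and $k_0\in G(\bar k[t])$. Since $x_0l$ is an integral point of $\bar X$, the value $\chi(l)$ is integral at $t_0$.

If $\eta\circ\operatorname{Ad}l$ were integral there, then $\chi(l)^{-1}$ would be integral by (a). So $x_0l$ would lie in the locus $\Delta_\chi\ne0$, which is contained in $X$. This is excluded.

Thus $\eta\circ\operatorname{Ad}l$ has a pole at $t_0$ on some root group $u_\beta$ of $U^-$. Choose $f\in\bar k[t]$ with $\operatorname{res}\,e\,\eta(lu_\beta(f)l^{-1})=1$, and put

$$\varepsilon_c=k_0^{-1}u_\beta(cf)k_0\in G(\bar k[c,t]).$$

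At $\zeta$ we then have

$$x\varepsilon_c=x,\qquad\operatorname{res}\,e\,w(ag_1\varepsilon_cg_1^{-1})=c. \tag{9.4}$$

*The flow.* By [DS], the two bundles have $B$-reductions on $\mathbb P^1$ over an étale neighborhood $\operatorname{Spec}R$ of $\zeta$. After shrinking, they are trivial on $\mathbb A^1_R$. So we may take $g_1,g_2\in G(R[t][1/P])$.

Replace $x$ by $x\varepsilon_c$. The functions $P_0^\kappa\Delta_i(x\varepsilon_cm,\xi)$ lie in $R[c,t][1/\prod z_j]$. They equal $Q_iz_i$ along the line $\mathsf L=\{\zeta\}\times\mathbb A^1$.

Coprime factorizations lift uniquely étale locally. Hence there is an étale scheme $\mathcal U$ over $\operatorname{Spec}R[c]$, containing $\mathsf L$, on which these functions factor as $Q_i'\tilde z_i$. Here $Q'_i$ is monic and equals $Q_i$ along $\mathsf L$. Put $P'=P_0\prod Q_i'$. Shrink $\mathcal U$ so that $z_i,\tilde z_i,e$ are prime to $PP'$.

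Normalization defines $\varphi:\mathcal U\to\bar Z$. Let $\mathrm{pr}:\mathcal U\to\bar Z$ be the projection. Both maps send $\mathsf L$ to $\zeta$. They agree on $c=0$ near $(\zeta,0)$, so by the fiberwise criterion $(\varphi,c)$ is étale at that point. Shrink $\mathcal U$, replacing $\mathsf L$ by a nonempty open subset, so that $\varphi$ is smooth of relative dimension one.

The points $x$ and $x\varepsilon_c$ leave $X$ at the same places. Therefore $\varphi^{-1}(Z)=\mathrm{pr}^{-1}(Z)$. On this open set $\varphi^*\mathrm{IC}_Z\simeq\mathrm{pr}^*\mathrm{IC}_Z$, since both maps are smooth of the same relative dimension.

*The potential.* On the same open set,

$$k_1\varepsilon_cmk_2^{-1}=h\cdot ag_1\varepsilon_cg_1^{-1}\cdot n.$$

Taking residues along $PP'$ in (9.3), we get

$$\varphi^*W-\mathrm{pr}^*W=E,\qquad E=\operatorname{res}\,e\,w(ag_1\varepsilon_cg_1^{-1}).$$

The function $E$ is regular on all of $\mathcal U$. Indeed the $\Delta_i(ag_1\varepsilon_cg_1^{-1})$ are units on the punctured formal neighborhood of $PP'=0$. Smooth base change now gives

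$$\varphi^*R\jmath_*\mathcal K_\psi\simeq\mathrm{pr}^*R\jmath_*\mathcal K_\psi\otimes\mathcal L_{\psi_0}(E).$$

Restrict to $\mathsf L$ and use (9.4). The constant complex with stalk $(R\jmath_*\mathcal K_\psi)_\zeta$ is isomorphic to its tensor product with $\mathcal L_{\psi_0}(c)$. The latter sheaf is nonconstant on every nonempty open subset of the line. So the stalk is zero.

If instead $\xi$ leaves $Y$, construct $\varepsilon_c$ from $g_2$ and $(N,\theta)$, with positive and negative roots exchanged. Replace $\xi$ by $\xi\varepsilon_c^{-1}$. The same argument applies, with $ag_2\varepsilon_cg_2^{-1}$ in place of $ag_1\varepsilon_cg_1^{-1}$. ∎

# CHAPTER IV. THE COMPARISON

## 10. The Unit Element

**(10.1)** Fix matching data. We use the same space $\mathcal B$ for both. Agreement on a stratum will always mean agreement for every $k'$.

**THEOREM 10.1.** $I=I'$.

*Proof.* Both sides vanish outside $\Lambda^+$ and equal $1$ on the stratum $0$. Let $\nu>0$, and assume agreement on smaller strata. Form $\mathcal I-\mathcal I'$ with no marked point.

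The local valuations satisfy $\sum\deg(\mathfrak p)\nu_{\mathfrak p}=\nu$. So the difference vanishes unless $Q_i=(t-c)^{\nu_i}$ for all $i$ and a single $c\in k'$. There are $q$ choices of $c$, whence

$$\sum_{\mathcal B(k')}|\mathcal I-\mathcal I'|^2\le q\,\|I-I'\|_\nu^2.$$

This tends to zero by (6.2). Proposition 9.1 and Lemma 8.1 give $\mathcal I=\mathcal I'$. Taking $c=0$ gives agreement on the stratum $\nu$. ∎

## 11. The Hecke Algebra

**LEMMA 11.1.** *Let $V,V'$ be any virtual representations. If $I_V$ and $I'_{V'}$ agree on all strata smaller than $\nu$, then their difference on the stratum $\nu$ is an Artin constant.*

*Proof.* Use one marked point. By Theorem 10.1 and the hypothesis, $\mathcal I-\mathcal I'$ is supported on the subvariety $\mathcal C$ where every $Q_i$ is a power of $t$. This is smooth and closed of dimension $D$.

By Proposition 7.1 there is an Artin constant $\tau$ such that $\mathcal I-\mathcal I'-\tau q^{-D/2}1_{\mathcal C}$ has square sum tending to zero. This function is self-dual, so it vanishes. ∎

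**(11.1)** We now prove case 1 of the Main Theorem. The condition on $(f,f')$ is a system of linear equations with integer coefficients in the bases of characters, and it is stable under $g\mapsto g^{-1}$. So it suffices to prove $I_V=I'_{V'}$ for integral combinations $V,V'$ with the same restriction to $\hat A$.

Suppose that this fails. By (5.2), the supports lie in finitely many translates of $\Lambda^+$, so there is a minimal stratum $\nu$ of disagreement. By Lemma 11.1 the difference there is an Artin constant $\tau\ne0$. Choose $M_0\ge0$ with $|\nu+\bar\mu|\le M_0$ for every weight $\mu$ of every constituent of $V$ and $V'$.

**(11.2)** *Very dominant coweights.* There are $\lambda\in X_*(T)$ and $\lambda'\in X_*(T')$, arbitrarily far inside the dominant chambers, with $\bar\lambda=\bar\lambda'$.

To see this, note that the $\gamma_i$ determine the spherical roots, which are linearly independent. Choose an element of $\Lambda$ positive on all of them. For either datum, consider the rational span of the cocharacters $\alpha^\vee-\beta^\vee\in X_*(T_0)$, one for each color of type G. An element of this span killed by all these $\alpha$ is killed by every simple root, and so is zero. Adding a suitable element of the span, we obtain a lift on which $\alpha$ and $\beta$ agree for every such pair. This lift is strictly dominant. Now take a large common multiple.

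Let $R_d(e)$ be the right side of (5.2) with the terms $\theta_\alpha$ omitted. Then $R_0=1$, and $R_d=0$ for $d\notin\Lambda^+$. If $\lambda$ is dominant enough, (5.2) gives

$$I_\lambda=R_d\quad\text{on the stratum }d-\bar\lambda,\qquad|d|\le M_0. \tag{11.1}$$

We take $\lambda,\lambda'$ so dominant that this also holds for the finitely many translates of them used below.

Put $E=V_\lambda$. We construct

$$E'=\sum_{d\in\Lambda^+,\ |d|\le M_0}c_dV'_{\lambda'-d}$$

so that $I_E=I'_{E'}$ on every stratum $d-\bar\lambda$ with $|d|\le M_0$. Start with $c_0=1$, and proceed by increasing $|d|$. By Lemma 11.1, the remaining difference on the stratum $d-\bar\lambda$ is an Artin constant $c_d$. Adding $c_dV'_{\lambda'-d}$ removes it, and otherwise affects only larger strata.

For very dominant $\lambda$ we have $V\otimes V_\lambda=\sum_\mu\dim V(\mu)\,V_{\lambda+\mu}$. So on a stratum $\nu_0\le\nu-\bar\lambda$, formula (11.1) gives

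$$I_{V\otimes E}=\sum_\mu\dim V(\mu)\,R_{\nu_0+\bar\lambda+\bar\mu}.$$

By the construction of $E'$, the function $I'_{V'\otimes E'}$ is given by the same sum, with the weights of $V'$ in place of those of $V$. Since $V$ and $V'$ agree on $\hat A$,

$$I_{V\otimes E}=I'_{V'\otimes E'}\quad\text{on all strata }\nu_0\le\nu-\bar\lambda. \tag{11.2}$$

**(11.3)** *The collision.* Form $\mathcal I$ and $\mathcal I'$ with total valuation $\nu-\bar\lambda$. Attach $V,V'$ to the point $y$, and $E,E'$ to the point $0$. At $y=0$ the two functions agree, by (11.2) and Theorem 10.1.

Suppose that $y\ne0$. Let $\nu_y$ and $d-\bar\lambda$ be the valuations at $y$ and $0$. Both products vanish unless $d$ and the valuations at unmarked places lie in $\Lambda^+$, and $\nu_y+\bar\mu\in\Lambda^+$ for one of the weights $\mu$ above. In that case $\nu_y\le\nu$ and

$$|d|\le|\nu-\nu_y|\le|\nu+\bar\mu|\le M_0.$$

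So all factors agree except possibly the one at $y$. That one agrees too unless $\nu_y=\nu$. If $\nu_y=\nu$, then $d=0$ and there are no other factors.

Let $\mathcal C$ be the smooth closed subvariety, of dimension $D$, defined by

$$Q_i=(t-y)^{\kappa+\nu_i}\,t^{\kappa-\bar\lambda_i}.$$

We have shown that

$$\mathcal I-\mathcal I'-\tau q^{-D/2}1_{\mathcal C}=-\tau q^{-D/2}1_{\mathcal C\cap\{y=0\}}.$$

The left side is self-dual, and the right side has square sum $O(1/q)$. Lemma 8.1 gives $\tau=0$, a contradiction. This proves case 1 of the Main Theorem, and with Section 3 it proves Corollary 4.1 in positive characteristic. ∎

## 12. Characteristic Zero

**(12.1)** Data over $\mathbb Q$ spread out, and their reductions are matching data for all but finitely many primes. We use the transfer principle of Cluckers and Loeser [CL, §9]. It applies to an identity between integrals of motivic constructible exponential functions with parameters. Once the residual characteristic exceeds a bound depending on the functions, the validity of the identity for all parameters and all additive characters of the prescribed conductor depends only on the residue field. Their convention on conductors is converted to ours by taking a uniformizer as a parameter.

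Formula (5.1) holds over every $F$. In it we may replace $t^\lambda$ by a variable element of $T(F)$ of valuation $\lambda$. After clearing the volumes of $H(\mathcal O)$ and $H'(\mathcal O)$, it is an integral of the required kind, uniformly in $a$ and $\lambda$, apart from a possible factor $q^{1/2}$.

That factor is governed by the parity of $m(\nu+\bar\lambda)$, where $m(d)=\sum_{i\le r}m_id_i$. Since $m$ takes the value $2$ on every simple coroot, its parity is constant on the weights of an irreducible representation. We may therefore treat the two parities separately and cancel the factor. Case 2 of the Main Theorem now follows from case 1.

**(12.2)** For Corollary 4.1 we must transfer the identity

$$I_\lambda=\sum_\mu[V_\lambda:V'_\mu]\,I'_\mu$$

for all $\lambda$ at once. We use the device of [CCH]. By the formulas of Weyl and Kostant, $[V_\lambda:V'_\mu]$ is an alternating sum of numbers of lattice points in rational polytopes whose defining inequalities depend affinely on $(\lambda,\mu)$. It is therefore a constructible function of $(\lambda,\mu)$, with finite support in $\mu$ for each $\lambda$.

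The whole family is thus a single identity of constructible exponential functions. One application of the transfer principle completes the proof. ∎
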